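# Automorphisms of quantum groups, quantum tori, and theta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the automorphism group of the algebra $U_q(\mathfrak g)$ for every simple Lie algebra $\mathfrak g$ of rank at least two and transcendental $q$. Each automorphism is a Lusztig braid symmetry composed with a monomial change of the Chevalley generators, and the braid is unique up to full twists. The same holds for Poisson automorphisms of the dual group $G^*$. The proof uses theta functions to lift a torus realization of $\mathbb C[G^*]$ to an infinite cyclic cover, where the braid can be recovered one Garside factor at a time.

## Introduction

Schrader and Shapiro [SS15] used the Grothendieck–Springer resolution to embed $U_q(\mathfrak g)$ into a quantum torus. They were motivated by the ring-theoretic information that such embeddings carry, and asked what cluster mutations mean for the quantum group. Cluster realizations followed in [SS19, Ip18, GS19], and Goncharov and Shen showed that Lusztig's braid symmetries are induced by mutations. It is natural to ask whether $U_q(\mathfrak g)$ has further symmetries, coming from mutations or not.

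For the positive part $U_q(\mathfrak n_+)$ the corresponding question was the Andruskiewitsch–Dumas conjecture, which Yakimov [Yak14] proved using quantum tori. There the group is a finite extension of a torus. The full quantum group is different, since its automorphisms have unbounded degree. The only complete answer we know of in the literature is for $\mathfrak{sl}_2$, due to Alev and Chamarie [AC92].

In this paper we solve the problem in all remaining types, by a uniform argument. Let $\mathrm{Br}$ be the braid group of $\mathfrak g$, let $\Delta$ be the positive lift of $w_0$, and let $\Gamma$ be the group of diagram automorphisms. Let $\mathcal M$ be the group of automorphisms which multiply each Chevalley generator by a unit. For transcendental $q$ we obtain an exact sequence
$$
1\longrightarrow\mathcal M\longrightarrow \operatorname{Aut}U_q(\mathfrak g)\longrightarrow \bigl(\mathrm{Br}/\langle\Delta^2\rangle\bigr)\rtimes\Gamma\longrightarrow 1 .
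$$

The quantum group is attached to a punctured disk with two marked boundary points. The universal cover of this disk gives a larger algebra, the ring of $q$-characters. Its elements have a width, which braid symmetries can decrease. The main difficulty is to lift the images of the Chevalley generators to this cover. We show that they are theta functions lying on chambers of a scattering diagram, and that positivity forces these chambers to lift. We do not need to know that the chambers can be reached by mutations.

Several ideas come from elsewhere. Passing to the center at a root of unity follows the treatment of Weyl algebras in [BK05]. Valuations were used to study automorphisms of character varieties in [MS21], and scattering diagrams were folded in [Zho20]. Proposition 4.2 is an analogue of Asai's description of chambers [Asa21], and Proposition 4.3 imitates the principle that rigid modules are gradable. Section 6 is modelled on work about spherical objects [BT11, BDL23, HW24]. Our main external inputs are the positivity theorems of [GHKK18], the valuative independence theorem of [CMMM25], and the Weyl group action of [IIO21]. We do not treat algebraic values of $q$.

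Section 1 introduces the cover and its quotients, and Section 2 summarizes the notation. Section 3 recalls theta functions, and Section 4 proves the lifting result. Section 5 applies it to automorphisms, and Section 6 recovers the braid. The main theorems are in Section 7, followed by an example in Section 8.

## 1. Poisson geometry

### 1.1. Conventions

Let $\mathfrak g$ be simple of rank $r\ge2$, with Coxeter number $h$, Weyl group $W$, and weight and root lattices $P$ and $Q$. Put $d_i=(\alpha_i,\alpha_i)/2$, $a_{ij}=(\alpha_i,\alpha_j)/d_i$ and $\alpha_{i^*}=-w_0\alpha_i$. Let $k$ be a field of characteristic zero and $q\in k$ transcendental over $\mathbb Q$.

We write $U$ for the simply connected quantum group over $k$, with generators $E_i,F_i,K^\lambda$ ($\lambda\in P$) and relations as in [SS15]. Put $K_i=K^{\alpha_i}$. The braid group acts by Lusztig's symmetries $T_b$, normalized by $T_i(E_i)=-K_i^{-1}F_i$.

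The units of $U$ are the nonzero multiples of the $K^\lambda$. An automorphism is *monomial* if, for some $\varsigma\in\Gamma$, it sends $E_i$ and $F_i$ to unit multiples of $E_{\varsigma i}$ and $F_{\varsigma i}$. By the defining relations, these are exactly the maps
$$
K^\lambda\mapsto c(\lambda)K^{\varsigma\lambda},\qquad E_i\mapsto a_iK^{\mu_i}E_{\varsigma i},\qquad F_i\mapsto c(\alpha_i)a_i^{-1}F_{\varsigma i}K^{-\mu_i},
\tag{1.1}
$$
where $a_i\in k^\times$, $c\in\operatorname{Hom}(P/2Q,k^\times)$, and $\mu_i\in P$ satisfy $(\mu_i,\alpha_{\varsigma j})=(\mu_j,\alpha_{\varsigma i})$. Those with $\varsigma=1$ form $\mathcal M$.

The semiclassical limit of $U$ is the Poisson algebra
$$
R=\mathbb C[G^*]=\mathbb C[N_+]\otimes\mathbb C[K^{\pm1}]\otimes\mathbb C[N_-],
$$
see [DP93]. The outer factors are generated, as Poisson algebras, by the $E_i$ and the $F_i$. After rescaling,
$$
\{E_i,K^\lambda\}=(\lambda,\alpha_i)E_iK^\lambda,\quad \{F_i,K^\lambda\}=-(\lambda,\alpha_i)F_iK^\lambda,\quad \{E_i,F_j\}=2d_i\delta_{ij}(K_i-K_i^{-1}).
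\tag{1.2}
$$
Monomial automorphisms of $R$ are defined in the same way. Let $I\subset R$ be the ideal generated by the elements of nonzero weight. The Poisson center $Z$ consists of the class functions on $G$ [DKP92], so it injects into $R/I=\mathbb C[K^{\pm1}]$.

### 1.2. The universal cover

Color the Dynkin diagram by $\epsilon_i\in\{0,1\}$ so that neighbors differ. Let $c_p$ be the product of the $s_i$ with $\epsilon_i\equiv p \pmod 2$, so that $w_0=c_0\cdots c_{h-1}$. Let $V_\infty$ be the set of pairs $(i,p)$ with $p\equiv\epsilon_i$. We call $i$ the *row* and $p$ the *column*. Define
$$
\gamma_{i,p}=c_0\cdots c_p\,\omega_i,\qquad \beta_{i,p}=c_0\cdots c_{p-1}\alpha_i=\gamma_{i,p-2}-\gamma_{i,p},
$$
extended $2h$-periodically to negative $p$. Columns $0,\dots,h-1$ list the positive roots, and $\beta_{i^*,p+h}=-\beta_{i,p}$.

Let $\mathbb C[M_\infty]$ be the Laurent ring in variables $Y_{i,p}$ of weight $\beta_{i,p}$. We write $Y^m$ for its monomials. It carries the bracket $\{Y^m,Y^{m'}\}=\Lambda(m,m')Y^{m+m'}$ determined by
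$$
\{Y_{i,p},Y_{j,s}\}=\operatorname{sgn}(s-p)\,(\beta_{i,p},\beta_{j,s})\,Y_{i,p}Y_{j,s}.
\tag{1.3}
$$
The shift $D\colon Y_{i,p}\mapsto Y_{i^*,p+h}$ is Poisson. Put $\tau=D^2$. For homogeneous $f,g$ set
$$
\{f,g\}'=\{f,g\}-(\operatorname{wt}f,\operatorname{wt}g)fg .
$$
We say that $f$ and $g$ *log-commute* if $\{f,g\}\in\mathbb C fg$.

Consider the monomials
$$
X_{i,p}=Y^{\kappa_{i,p}}=Y_{i,p}^{-1}Y_{i,p+2}^{-1}\prod_{j\ne i}Y_{j,p+1}^{-a_{ji}} .
$$
The roots in two adjacent columns form a basis of $Q$, so the $\kappa_v$ form a basis of the weight zero sublattice. Let $C$ be the monoid they generate, and write $m'\preceq m$ if $m'-m\in C$. The function $\operatorname{ht}Y_{i,p}=\langle\omega_i,\rho^\vee\rangle$ satisfies $\operatorname{ht}X_v=-1$.

An exponent is *dominant* if all $Y_v$ occur in it to nonnegative powers. A Laurent polynomial is *pointed at $m$* if it is $Y^m$ plus lower terms, and *positive* if its coefficients are nonnegative. Looking at the extreme columns of $\kappa\in C$ gives the following:

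(1.4) If $u$ and $u+\kappa$ are dominant and $u$ is supported in columns $[a,b]$, then $\kappa$ only involves the $\kappa_v$ in columns $[a,b-2]$.

The next theorem collects the semiclassical form of known results on quantum Grothendieck rings. See [HL15, HL16, KKOP21] in simply laced type, and [KO23, JLO24, JLO23] in general.

**Theorem 1.1.** *Let $\widehat R=\bigcap_i\mathbb C\bigl[Y_{j,p}^{\pm1}\ (j\neq i),\ Y_{i,p}(1+X_{i,p})\bigr]$.*

1. *The ring $\widehat R$ is a Poisson subalgebra, freely generated as a commutative algebra by elements $\chi_{i,p}$. Here $\chi_{i,p}$ is pointed at $Y_{i,p}$ and has the unique lowest monomial $Y_{i^*,p+h}^{-1}$.*
2. *The ratio $\chi_{i,p}/Y_{i,p}$ is a polynomial in the $X_v$ from columns $[p,p+h-2]$. For the quiver on these vertices (see §3.1), it is the $F$-polynomial of the cluster variable whose $g$-vector is minus the basis vector at $(i,p)$.*
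3. *The $\chi_v$ in columns $[sh,sh+h-1]$ generate a Poisson subalgebra $\widehat R_s\simeq\mathbb C[N_+]$. Its Chevalley generators $e_{i,s}=D^se_{i,0}$ are the $\chi_v$ of weight $(-1)^s\alpha_i$. For $s<s'$ one has $\{e_{i,s},e_{j,s'}\}'=2d_i\delta_{ij}\delta_{s',s+1}$.*
4. *The braid group acts by Poisson automorphisms commuting with $D$. One has $T_ie_{i,s}=e_{i,s+1}$, and for $j\ne i$ the element $T_ie_{j,s}\in\widehat R_s$ is given by Lusztig's formula.*

### 1.3. Folding

For $n\ge1$, let $\mathbb C[M_n]$ be generated by the $Y_{i,p}^{\pm1}$ and the $K^\lambda$, subject to
$$
Y_{i,p+2hn}=K^{2\beta_{i,p}}Y_{i,p}.
$$
Define its bracket by (1.3) for $|p-s|<2hn$, together with $\{Y_{i,p},K^\lambda\}=(\lambda,\beta_{i,p})Y_{i,p}K^\lambda$ and $\{K^\lambda,K^\mu\}=0$. Let $\pi_n\colon\mathbb C[M_\infty]\to\mathbb C[M_n]$ be the natural ring homomorphism, and put $\pi=\pi_1$. The shift descends, with $DK^\lambda=K^{-\lambda}$.

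The image of $\kappa_v$ depends only on the class of $v$ in $V_n=V_\infty/\tau^n$. These images are linearly independent, because the kernel of $M_\infty\to M_n$ is $(\tau^n-1)$ applied to the weight zero sublattice. We therefore keep the terminology of §1.2, placing no condition on the powers of $K$ in a dominant exponent.

Let $R_n$ be generated by $\pi_n(\widehat R)$ and the $K^\lambda$. For each dominant $m\in M_n$ there is one monomial $\chi^m$ in the $\pi_n\chi_v$ and $K^\lambda$ which is pointed at $m$. These *standard monomials* form a basis of $R_n$.

**Proposition 1.2.** *The ring $R_n$ is a Poisson subalgebra, and the braid action descends to it. There is a Poisson isomorphism $R\simeq R_1$ with $E_i=\pi(e_{i,0})$ and $F_i=K_i\pi(e_{i,1})$. The two braid actions agree up to rescaling the generators.*

*Proof.* For $g$ of weight $\nu$, a check on the variables $Y_v$ gives
$$
\{\pi_nf,\pi_ng\}=\pi_n\{f,g\}+\sum_{j>0}K^{-2j\nu}\pi_n\{f,\tau^{nj}g\}'-\sum_{j<0}K^{-2j\nu}\pi_n\{\tau^{nj}g,f\}' .
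$$
Both sums are finite. As a ring, $R_n$ is the quotient of $\widehat R[K^{\pm1}]$ by the relations $\tau^ng=K^{2\operatorname{wt}g}g$. This proves the first assertion, with $T_iK^\lambda=K^{s_i\lambda}$.

The formula and Theorem 1.1(3) show that $\pi$ is Poisson on $\widehat R_0$ and on $\widehat R_1$, and that (1.2) holds. Twisting by $g\mapsto K^{-\operatorname{wt}g}g$ is Poisson as well. The bracket on $R$ is determined by its three factors and (1.2), so $R\simeq R_1$. The last assertion follows by comparing the formulas on generators. ∎

## 2. A guide to the notation

We work at three levels. The algebras $\mathcal A_n$ are defined in the next section.

| Surface | Poisson algebra | Cluster algebra |
|---|---|---|
| punctured bigon | $R=R_1$ | $\mathcal A_1$ |
| its $n$-fold cover | $R_n$ | $\mathcal A_n$ |
| its universal cover | $\widehat R$ | |

Given an automorphism $\phi$ of $R$, we recognize $\phi(E_i)$ as a theta function of $\mathcal A_1$. We lift it to $\mathcal A_n$ for a large prime $n$, and from there to $\widehat R$. The surfaces only serve as motivation.

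## 3. Preliminaries on theta functions

### 3.1. The cluster algebras

Let $\mathbb C[L_n]$ be generated by $A_{i,p}^{\pm1}$, $K^\lambda$ and $t^\lambda$ ($\lambda\in P$), subject to
$$
A_{i,p+2hn}=t^{-\omega_i}K^{2\gamma_{i,p}}A_{i,p}.
$$
Grade it by $\deg A_{i,p}=\omega_i$ and $\deg K^\lambda=\deg t^\lambda=0$. Setting $Y_{i,p}=A_{i,p-2}/A_{i,p}$ identifies $\mathbb C[M_n]$ with the degree zero part. The product of the $X_v$ along row $i$ is $t^{-\alpha_i}$, and the radical of $\Lambda$ is the lattice of the $t^\lambda$. We continue to write $Y^m$ for monomials with $m\in L_n$.

Let $g(m)\in\mathbb Z^{V_n}$ record the exponents of the $A_v$. The monomials with $g(m)=0$, namely the $K^\mu t^\nu$, are called *frozen*. Put
$$
\langle m,\kappa_{i,p}\rangle=d_i\,g_{i,p}(m),\qquad \xi_m=\langle m,\cdot\rangle .
$$
For $m\in M_n$ this pairing equals $-\Lambda/2$, and we extend it to $M_n\times M_n$ by that formula.

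Thus the $A_v$ form a skew-symmetrizable seed of full rank, whose $\hat y$-variables are the $X_v$. Let $\mathcal A_n$ be its upper cluster algebra, with frozen variables inverted, and let $\widetilde R_n$ be the degree zero part.

Elements of $R_n$ are Laurent in all clusters adjacent to the initial one, so $R_n\subset\widetilde R_n$ by [BFZ05]. Since the $\kappa_v$ are primitive, $\mathcal A_n$ is factorial [CK22]. Its cluster variables are prime, and its units are the multiples of frozen monomials. The quiver in Theorem 1.1(2) is a full subquiver of ours, so each $\pi_n\chi_v$ is a cluster monomial.

Our quiver belongs to the family $Q_m$ of Inoue, Ishibashi and Oya, with $m=hn$. In our notation their results read as follows.

**Theorem 3.1** [IIO21]. *Let $s_i$ fix the $K^\lambda$ and the $A_{j,p}$ with $j\ne i$, and let it act by $t^\lambda\mapsto t^{s_i\lambda}$ and*
$$
A_{i,p}\longmapsto A_{i,p-2}^{-1}\prod_{j\ne i}A_{j,p-1}^{-a_{ji}}\ \sum_{a=0}^{hn-1}X_{i,p-2}X_{i,p-4}\cdots X_{i,p-2a}.
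$$
*Up to frozen factors, $s_i$ carries the initial seed to a seed obtained by mutations in row $i$. Composing these along a reduced word for $w_0$ gives a maximal green sequence.*

One checks from the formula that $s_i$ fixes $Y_{i,p}(1+X_{i,p})$. Hence it fixes $R_n$. It sends degree $\lambda$ to degree $s_i\lambda$. In particular, each degree $\pm\omega_i$ contains at least two cluster variables, and $\operatorname{Frac}\widetilde R_n=\mathbb C(M_n)$.

### 3.2. Wall-crossing

For nonzero $\kappa\in C$ define a derivation by $H_\kappa(Y^m)=\langle m,\kappa\rangle Y^{m+\kappa}$. Its *order* is $-\operatorname{ht}\kappa$. Let $\mathbb G$ be the pro-unipotent group whose Lie algebra is topologically spanned by the $H_\kappa$.

Let $\Psi=\Psi_n\in\mathbb G$ be the path-ordered product from the positive to the negative chamber of the cluster scattering diagram [GHKK18]. Each real functional $\xi$ on the span of $C$ gives a unique factorization
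$$
\Psi=\Psi_+^\xi\,\Psi_0^\xi\,\Psi_-^\xi,
$$
whose factors involve the $H_\kappa$ with $\xi(\kappa)$ positive, zero and negative respectively. Put $f_\xi=\Psi_-^\xi(f)$. If $\xi$ is interior to the cone of a cluster, this is the Laurent expansion of $f$ in that cluster. In particular, $\Psi f$ is a Laurent polynomial for $f\in\mathcal A_n$.

Write $\operatorname{Newt}f$ for the Newton polytope. For a ring $B$ of Laurent polynomials, put
$$
\mathcal L_B(f)=\{g\in B\mid\operatorname{Newt}g\subset\operatorname{Newt}f\}.
$$
We use the following properties of the theta functions $\theta_m$, $m\in L_n$.

* **(Θ1)** The $\theta_m$ are pointed at $m$ and form a basis of $\mathcal A_n$ with nonnegative structure constants. This basis contains the cluster monomials. It is stable under frozen monomials, $D$ and the $s_i$. Setting some $X_v$ to zero gives the theta functions of the remaining subquiver.
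* **(Θ2)** Every $(\theta_m)_\xi$ has nonnegative coefficients.
* **(Θ3)** If $\Psi_0^\xi\ne1$, the lowest order part of $\log\Psi_0^\xi$ is a positive combination of the $H_\kappa$.
* **(Θ4)** Suppose $\Psi_0^\xi=1$ and fix $c$. If $\xi_m$ is long enough and its direction is close enough to that of $\xi$, then $(\theta_m)_\xi\equiv Y^m$ modulo order greater than $c$.
* **(Θ5)** The Newton polytope of a finite sum $\sum a_m\theta_m$ contains that of each $\theta_m$ with $a_m\ne0$.

Properties (Θ1)–(Θ3) are from [GHKK18]. The basis property uses the maximal green sequence; see also [Qin24]. Property (Θ3) follows from the positivity of wall functions [GHKK18, Theorem 1.13]. Property (Θ5) is valuative independence [CMMM25].

For (Θ4), take a convex open cone around $\xi$ that misses the walls of order at most $c$. A broken line of order at most $c$ with initial exponent $m$ has all its exponents in this cone. Traced backwards from an endpoint in the cone, it never leaves the cone, so it never bends.

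We also need a standard fact about a torus with its invariant volume form $\Omega$. The monomial divisorial valuations are exactly the divisorial valuations along which $\Omega$ has a pole [GHK15]. Consequently:

(3.1) A birational map of tori which preserves $\Omega$ up to a scalar permutes the monomial valuations. It therefore preserves inclusions of Newton polytopes between functions regular on both tori.

### 3.3. The Weyl group

Call $u\in M_n$ *reduced* if it is dominant and has a zero entry in every row. Each monomial of $\mathbb C[M_n]$ is uniquely of the form $Y^ut^\nu$ with $u$ reduced. Put $Z_n=\mathbb C[t^{\pm1}]^W$.

The first part of the next statement describes functions on the Grothendieck–Springer resolution when $n=1$; compare [SS15, She22].

**Proposition 3.2.**

1. *The $\theta_u$ with $u$ reduced form a basis of $R_n$ over $Z_n$. Moreover $\widetilde R_n=R_n\otimes_{Z_n}\mathbb C[t^{\pm1}]$, and $Z_n$ is the Poisson center of $R_n$.*
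2. *On $R_n$, the automorphism $\Psi_n$ agrees with the monomial map $Y^m\mapsto Y^{-D^{-1}m}$.*

*Proof.* (1) Let $u$ be reduced, and set $X_v=0$ outside row $i$. Then $\theta_u$ becomes a theta function of an oriented cycle. Since $u$ has a zero in row $i$, this is the cluster monomial given by the $\mathfrak{sl}_2$ $q$-character with highest monomial $Y^u$. It is a polynomial in the $Y_{i,p}(1+X_{i,p})$ over the other rows, so it is fixed by $s_i$.

Now $s_i$ preserves the grading by $M_n/\sum_p\mathbb Z\kappa_{i,p}$, and we have just described the top component of $\theta_u$ in this grading. So the theta function $s_i\theta_u$ is pointed at $u$, and equals $\theta_u$.

Thus $W$ acts on $\widetilde R_n=\bigoplus_u\mathbb C[t^{\pm1}]\theta_u$ through the coefficients. Multiplying the $\theta_u$ by orbit sums of the $t^\nu$ gives a basis of the invariants, with one element pointed at each dominant exponent. The standard monomials are invariant and are pointed at the same exponents. Only finitely many dominant exponents lie below a given one, so $R_n=\widetilde R_n^W$. The rest follows.

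(2) By Theorem 3.1, the composite $\iota=\Psi\circ w_0$ is a monomial automorphism sending the $X_v$ to their inverses in some order. It agrees with $\Psi$ on $R_n$. The highest monomial of $\Psi\chi_{i,p}$ is $Y_{i,p}$, and that of $\iota\chi_{i,p}$ is $\iota(Y_{i^*,p+h}^{-1})$. This determines $\iota$ on $M_n$. ∎

## 4. Toric systems and their lifts

A *toric system* in $\mathcal A_n$ is a set of $|V_n|$ theta functions $\theta_{m_a}$ with linearly independent $g$-vectors, such that all monomials in them are theta functions. We allow frozen factors in these monomials. The *cone* of the system is spanned by the $\xi_{m_a}$.

**Lemma 4.1.** *Let $\xi$ be interior to the cone $\sigma$ of a toric system. Then $\Psi_0^\xi=1$ and $(\theta_{m_a})_\xi=Y^{m_a}$. The factors $\Psi^\xi_\pm$ do not depend on $\xi$.*

*Proof.* Suppose first that $\xi$ is generic, so that $\Psi_0^\xi=1$. Apply (Θ4) to $m$ and $m+m_a$, where $m$ is a long element of the monoid generated by the system. Taking the ratio gives $(\theta_{m_a})_\xi=Y^{m_a}$ to every order.

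This determines $\Psi_-^\xi$, and hence $\Psi_+^\xi$, independently of $\xi$. The sign conditions defining these factors hold at all generic points of $\sigma$, so they hold throughout its interior. ∎

We shall need a converse.

**Proposition 4.2.** *Let $\xi$ be rational with $\Psi_0^\xi=1$. Suppose that $f_\xi$ is a Laurent polynomial for every $f\in\mathcal A_n$. Then the primes $z$ for which $z_\xi$ is a monomial form, up to units, a toric system. Their $g$-vectors are a basis of $\mathbb Z^{V_n}$, and $\xi$ is interior to their cone.*

*Proof.* The map $f\mapsto f_\xi$ is the pullback along a rational self-map $\psi$ of the torus $\operatorname{Spec}\mathbb C[L_n]$. The $H_\kappa$ are divergence free, so $\psi^*\Omega=\Omega$.

*Step 1: $\psi$ is birational.* By (Θ2), the components of $\psi$ are positive Laurent polynomials. In logarithmic coordinates on the positive real points, $\psi$ gives a smooth map $\psi_{\mathbb R}$ with Jacobian $1$. It stays at bounded distance from the tropicalization $\psi^{\rm tr}$.

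Each linear piece of $\psi^{\rm tr}$ is a limit of derivatives of $\psi_{\mathbb R}$, so it has determinant $1$. Hence both maps are proper. A proper local diffeomorphism of Euclidean space is a diffeomorphism, so $\psi^{\rm tr}$ has degree one. As all its pieces preserve orientation, a generic point has exactly one preimage.

Take a generic monomial valuation of the target. The form $\Omega$ has a pole along each of its extensions, so these are monomial. There is therefore just one. Its ramification index and residue degree are $1$, since the corresponding linear piece is unimodular. Thus $\deg\psi=1$.

*Step 2: no divisor is contracted.* Let $A_v^-$ be the cluster variables of the negative chamber, so that each $\Psi A_v^-$ is a monomial. Up to monomial factors, write
$$
(A_v)_\xi=\Psi_-^\xi A_v=P_v,\qquad (A_v^-)_\xi=(\Psi_+^\xi)^{-1}\Psi A_v^-=P_v^- .
$$
Here $P_v$ and $P_v^-$ are polynomials in the $X$'s with constant term $1$. The functional $\xi$ is negative on the other terms of $P_v$, and positive on the other terms of $P_v^-$.

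In a common factor of $P_v$ and $P_{v'}^-$, the term of lowest order would be both the only term maximizing $\xi$ and the only term minimizing it. So $P_v$ and $P^-_{v'}$ are coprime.

Hence the generic point of any prime divisor $S$ of the source maps into the initial cluster torus or into the negative one. The map is étale there, because it preserves $\Omega$. So $f\mapsto\operatorname{ord}_Sf_\xi$ is the valuation $\operatorname{ord}_z$ of some prime $z\in\mathcal A_n$.

*Step 3: the toric system.* By Step 1, each monomial equals $f_\xi$ for some $f\in\operatorname{Frac}\mathcal A_n$. If a prime $z$ occurs in $f$, then by Step 2 the polynomial $z_\xi$ vanishes on no divisor. So it is a monomial. The exponents of these monomials thus generate $L_n$ modulo the frozen lattice. They are independent modulo that lattice by factoriality.

If $f$ is a product of such primes, then $\mathcal L_{\mathcal A_n}(f)=\mathbb Cf$ by (3.1). By (Θ5), $f$ is a multiple of a theta function. We obtain a toric system. Let $\sigma$ be its cone.

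*Step 4: the position of $\xi$.* Take a rational $\xi'$ interior to $\sigma$. Lemma 4.1 gives $\Psi_\pm^{\xi'}=\Psi_\pm^\xi$, so the factorization is constant along the segment $[\xi',\xi]$.

If $\xi$ is not interior, this segment meets $\partial\sigma$ in a positive multiple of some $\xi_m$, where $\theta_m$ is a monomial in the system. For any $u$, the function $\theta_{am+u}$ occurs in $\theta_m^a\theta_u$. By (Θ1) and (Θ2), the support of $(\theta_{am+u})_\xi$ lies in that of $Y^{am}(\theta_u)_\xi$. Its order is therefore bounded independently of $a$.

By (Θ4), it is a monomial for large $a$. So $\xi_{am+u}\in\sigma$ for large $a$. Since $u$ was arbitrary, this contradicts $\xi_m\in\partial\sigma$. ∎

**Proposition 4.3.** *Let $x\in R$ be a monomial in a toric system of $\mathcal A_1$. Then $K^\mu x=\pi(\hat x)$ for some $\mu\in P$ and some positive pointed $\hat x\in\widehat R$.*

*Proof.* Write $x=\theta_m$, and let $\sigma$ be the cone of the system. The $s_i$ fix $x$ and permute toric systems. We may therefore assume that the set $\sigma^+$ of interior points of $\sigma$ with regular dominant degree is nonempty. It is open, and $\xi_m$ lies in its closure because $\deg x=0$.

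Let $n$ be a large prime. Define $\varpi\colon\mathbb C[L_n]\to\mathbb C[L_1]$ by $A_{i,p}\mapsto A_{i,p}$, $K^\lambda\mapsto K^{n\lambda}$ and $t^\lambda\mapsto t^{n\lambda}$. Then $\varpi\pi_n=\pi$ and
$$
\sum_{j=0}^{n-1}\langle u,\tau^j\kappa\rangle=\langle\varpi u,\varpi\kappa\rangle .
$$
So $H_\kappa\mapsto\frac1nH_{\varpi\kappa}$ defines a homomorphism from the $\tau$-invariant part of $\mathbb G$ at level $n$ to $\mathbb G$ at level $1$. It is compatible with $\varpi$.

By Proposition 3.2(2), the image of $\Psi_n$ and the element $\Psi_1$ act in the same way on all the $\pi\chi_v$. Working order by order, we see that their ratio involves only those $H_\kappa$ with $\langle M_1,\kappa\rangle=0$. These are the $\kappa$ with $Y^\kappa=t^{-\nu}$, where $\nu$ is a sum of positive roots. Every $\xi\in\sigma^+$ is positive on them.

Regard $\xi\in\sigma^+$ as a functional at level $n$ through $\varpi$. By uniqueness of the factorization, $(\Psi_n)_-^\xi$ maps to $(\Psi_1)_-^\xi$, and $(\Psi_n)_0^\xi$ maps to $(\Psi_1)_0^\xi=1$. A positive combination of the $H_\kappa$ has nonzero image. So (Θ3) gives
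$$
(\Psi_n)_0^\xi=1\qquad\text{for all }\xi\in\sigma^+ .
$$
The factorization of $\Psi_n$ is then locally constant on $\sigma^+$ to each order, and hence constant.

For $f\in\mathcal A_n$ we have $f_\xi=\Psi_-^\xi f=(\Psi_+^\xi)^{-1}\Psi f$. The first expression bounds each functional from $\sigma^+$ from above on the support of $f_\xi$. The second bounds it from below. Since $\sigma^+$ is open and $\varpi$ has finite fibers on $C$, the support is finite.

Proposition 4.2 now gives a $\tau$-stable toric system in $\mathcal A_n$. Its cone contains the pullback of $\sigma^+$, and hence that of $\xi_m$. The map $\tau$ permutes the $g$-vectors of the system, which form a basis of $\mathbb Z^{V_n}$. It has trace zero and prime order, so all its orbits are free.

The pullback of $g(m)$ is therefore a sum of full orbits. Choose one element from each of these orbits and multiply them. We get a theta function $\theta_u$ with $(\theta_u)_\xi=Y^u$ and $g(\varpi u)=g(m)$. Since $(\varpi\theta_u)_\xi=Y^{\varpi u}$ and $x_\xi=Y^m$, the ratio $\varpi(\theta_u)/x$ is frozen.

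In particular $u$ has degree zero, and we may take it reduced. Then $\theta_u\in R_n$, so $\varpi(\theta_u)\in R$. By $W$-invariance, the ratio is some $K^\mu$.

It remains to pass to $\widehat R$. The height of $u$ equals that of $m$, so it is bounded independently of $n$. For large $n$, the support of $u$ therefore has a long gap. Up to a power of $K$, write $u=\pi_n(\hat u)$, where $\hat u$ is supported in the complementary columns $[a,b]$.

The standard monomials in $\theta_u$ have exponents $u+\kappa$, with $\kappa$ of order at most $\operatorname{ht}u$. Each such $\kappa$ misses many consecutive columns of the gap, so (1.4) applies. Hence $\theta_u=\pi_n(\hat x)$ for some $\hat x\in\widehat R$ pointed at $\hat u$ and supported in columns $[a,b+h]$. The map $\pi_n$ is injective on these columns, so $\hat x$ is positive. ∎

The last step of this proof also gives the following.

**Lemma 4.4.** *For $f\in\widehat R$, the space $\mathcal L_{\widehat R}(f)$ has a basis of positive pointed elements with distinct highest monomials.*

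*Proof.* This space is finite-dimensional. It lies in the span of the $\chi^u$ for $u$ in a finite set of dominant exponents, which we may take closed under passing to lower dominant exponents. For large $n$, each $\theta_{\pi_nu}$ lifts as above, and the lifts form another basis of this span. Now apply (Θ5) in $\mathcal A_n$. ∎

## 5. Images of the Chevalley generators

### 5.1. Theta functions

**Lemma 5.1.** *Let $Z'$ be a domain containing $Z_n$ and finite over it, with zero bracket. Every Poisson automorphism $\psi$ of $R_n\otimes_{Z_n}Z'$ sends each $\pi_n\chi_v$ to some $a\theta_u$, where $u$ is reduced and $a$ is a unit of $Z'$.*

*Proof.* The automorphism preserves the Poisson center $Z'$. Extend it to an algebraic closure $\mathbb F$ of $\operatorname{Frac}Z'$, and embed $\mathbb C[t^{\pm1}]$ in $\mathbb F$ over $Z_n$. Then $B=R_n\otimes_{Z_n}\mathbb F$ lies in the coordinate ring of a symplectic torus over $\mathbb F$, and has the same fraction field. By (3.1), $\psi\mathcal L_B(f)=\mathcal L_B(\psi f)$.

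Each $\mathcal L_B(f)$ is spanned by some of the $\theta_u$. To see this, expand coefficients in a basis of $\mathbb F$ over $\mathbb C(t)$, clear denominators and use (Θ5).

The element $\chi=\pi_n\chi_v$ is a monomial in a cluster chart, so $\mathcal L_B(\chi)=\mathbb F\chi$. Thus $\psi(\chi)=a\theta_u$ with $a\in Z'$. The basis element $\chi$ is divisible by $\psi^{-1}(a)$, so $a$ is a unit. ∎

For the rest of this section, $\phi$ is a Poisson automorphism of $R$ fixing all $K^\lambda$. It preserves weights and acts trivially on $R/I$, so it fixes $Z$. We extend it to $\widetilde R_1$ by fixing the $t^\lambda$. The extension preserves $\Omega$, so (3.1) applies.

We write $f\doteq g$ for equality up to a nonzero scalar, and put $E_i'=DE_i=K_i^{-1}F_i$.

**Proposition 5.2.** *Up to scalars, each of $\phi(E_i)$ and $\phi(E_i')$ is a monomial in a toric system.*

*Proof.* The ring $\widetilde R_1$ is cut out in $\mathbb C(M_1)$ by the valuations $\operatorname{ord}_z$, where $z$ runs over the homogeneous primes of $\mathcal A_1$. None of them is redundant. Indeed, by the remark after Theorem 3.1, there is an $f$ of degree $\deg z$ not divisible by $z$, and $f/z$ has a single pole. So these are the essential valuations of the Krull domain $\widetilde R_1$. Therefore $\phi$ induces a permutation $z\mapsto z'$ of the homogeneous primes up to units.

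Let $(z_a)$ be a cluster, $f$ a monomial in the $z_a'$, and $g\in\mathcal L_{\mathcal A_1}(f)$. Then $\phi^{-1}(g/f)$ has poles only along the $z_a$, so it is a Laurent polynomial in that cluster. It has no pole along any monomial valuation, so it is constant.

By (Θ5), every such $f$ is a multiple of a theta function. The $g$-vectors of the $z'_a$ are then independent by factoriality, so the suitably scaled $z_a'$ form a toric system. Now choose a cluster in which $E_i$, or $E_i'$, is a monomial. ∎

**Proposition 5.3.** *One has $\phi(E_i')\doteq D\phi(E_i)$.*

*Proof.* Let $x=\theta_m\in R$ be a monomial in a toric system, and let $\xi$ be interior to its cone. The map $f\mapsto f_\xi$ is Poisson. It turns the operator $-\frac12x^{-1}\{x,\cdot\}$ into $Y^u\mapsto\langle m,u\rangle Y^u$. Let $a_x^+(f)$ and $a_x^-(f)$ be the largest and smallest eigenvalues occurring in $f\in R$.

The functional $\xi_m$ is nonpositive on the terms of $\Psi_-^\xi$, and nonnegative on those of $\Psi_+^\xi$. So $a_x^+(f)$ can be read from $f$, and $a_x^-(f)$ from $\Psi f$. Proposition 3.2(2) gives
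$$
a_x^+(f)=\max\langle m,\operatorname{Newt}f\rangle,\qquad a_x^-(f)=-\max\langle Dm,\operatorname{Newt}f\rangle .
$$

In particular $a^-_{E_i}=-a^+_{E_i'}$. This is a statement about the Poisson algebra $R$, so it also holds for $\phi(E_i)\doteq\theta_m$ and $\phi(E'_i)\doteq\theta_{m'}$. Hence $\langle Dm,\cdot\rangle$ and $\langle m',\cdot\rangle$ define the same valuation on $R$.

By Proposition 3.2(1) and (Θ5), these valuations agree on $\widetilde R_1$, and so on $\mathbb C(M_1)$. Thus $Dm-m'$ lies in the radical of $\Lambda$. Both exponents are reduced, so $m'=Dm$. ∎

### 5.2. Commutation in the cover

**Lemma 5.4.** *The following hold.*

1. *$\mathcal L_R(E_iE_l')=\mathbb CE_iE_l'$ for $l\ne i$.*
2. *$\mathcal L_R(E_iE_i')\subset\mathbb CE_iE_i'+\mathbb C[K^{\pm1}]$.*
3. *$\mathcal L_R(E_iE_l)$ lies in the subspace of $\mathbb C[N_+]$ of weight $\alpha_i+\alpha_l$.*

*Proof.* Define $\delta\colon M_1\to Q$ by sending $K^\lambda$ to $0$ and $Y_v$ to the positive one of $\pm\beta_v$. All roots in a column have the same sign, and $\operatorname{wt}X_v=0$. Therefore $\delta(\kappa_v)\le0$ in each coordinate.

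Let $f$ be one of the three products, and let $g\in\mathcal L_R(f)$. The exponent $u$ of a standard monomial in $g$ lies below some monomial of $g$. So it satisfies $\delta(u)\le\alpha_i+\alpha_l$ and $\operatorname{wt}u=\operatorname{wt}f$. This proves the statements with coefficients in $\mathbb C[K^{\pm1}]$.

In (1) and (2), the coefficient of $f$ is constant, by comparing the Newton polytopes of the parts with $\delta=\alpha_i+\alpha_l$. In (3), the polytope $\operatorname{Newt}f$ lies in the span of columns $[0,2h-1]$. This span contains the supports of all elements of $\mathbb C[N_+]$ and is complementary to the $K^\lambda$, so again the coefficients are constant. ∎

By Propositions 4.3 and 5.2, there are positive pointed $\hat x_i\in\widehat R$ such that $\pi(\hat x_i)$ is a unit multiple of $\phi(E_i)$. Each may be replaced by any of its $\tau$-translates.

**Proposition 5.5.** *The $\hat x_i$ can be chosen so that $\hat x_i$ and $D^s\hat x_l$ log-commute for all $i,l$ and all $s\ge2$.*

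*Proof.* We first record two facts about linear terms. For a root $\beta$, the space $(I/I^2)_\beta$ is free of rank one over $\mathbb C[K^{\pm1}]$, with generator some $\pi\chi_v$. So $\phi$ acts on it by a unit. Also, the image of the weight $\beta$ part of $\widehat R$ has coefficients in $\mathbb C[K^{\pm2\beta}]$.

Put $f=\hat x_i\,D^s\hat x_l$ for any $s\in\mathbb Z$. The bracket of the two factors lies in $\mathcal L_{\widehat R}(f)$. By Lemma 4.4, this space is spanned by $f$ and by positive pointed elements $g$ whose highest monomial differs from that of $f$.

For such a $g$, the element $\pi g$ is nonzero and lies in $\mathcal L_R(\pi f)$. It does not contain the highest monomial of $\pi f$. By Proposition 5.3, $\pi f$ is a unit times $\phi(E_iE_l)$ for even $s$, and a unit times $\phi(E_iE_l')$ for odd $s$. By Lemma 5.4, such a $g$ can exist only in two cases.

*Case 1: $s=2j$, and $i,l$ are adjacent.* Put $\beta=\alpha_i+\alpha_l$. Here $\pi g$ is a combination of $\pi f\in I^2$ and a nonzero multiple of $K^{2j\alpha_l+\mu'}\phi(E_\beta)$, where $E_\beta$ is the root vector and $\mu'$ does not depend on $j$. Its linear coefficient is therefore a multiple of $K^{2j\alpha_l+\mu}$, with $\mu$ independent of $j$.

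We must have $2j\alpha_l+\mu\in2\mathbb Z\beta$. This holds for at most one $j$. The Dynkin diagram is a tree, so we can translate the $\hat x_i$ to make the exceptional value $j=0$ on every edge.

*Case 2: $s$ is odd and $i=l$.* Here $\pi g\in\mathbb C[K^{\pm1}]$, so the dominant highest exponent of $g$ is zero and $g=1$. Thus $\{\hat x_i,D^s\hat x_i\}=cf+c'$. Evaluating at the point where all $\chi_v$ vanish shows that $c'$ depends only on the linear term of $\hat x_i$.

That linear term is a combination of the $e_{i,2a}$. Its image in $I/I^2$ has unit coefficient, so only one $e_{i,2a}$ occurs. For $s\ge3$, Theorem 1.1(3) gives $c'=0$. ∎

## 6. Recovering the braid

Write $\widehat R_{\le s}$ and $\widehat R_{\ge s}$ for the products of the corresponding blocks. On these define, respectively,
$$
\partial_j^+f=\{f,e_{j,s+1}\}',\qquad \partial_j^-g=\{e_{j,s-1},g\}' .
$$
Both derivations act only on the factor $\widehat R_s$. There they are the limits of Lusztig's two families of skew derivations. We use the following standard facts [Lus93, Chapters 1, 38, 40].

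* The two families commute, and the joint kernel of either family on $\widehat R_s$ is $\mathbb C$.
* The kernel of $\partial_j^-$ on $\widehat R_s$ lies in $T_j\widehat R_s$.
* If $ws_j>w$, then $T_we_{j,s}\in\widehat R_s$. If $s_jw>w$, then $T_w^{-1}e_{j,s}\in\widehat R_s$.

Note also that $T_j^{-1}$ preserves $\widehat R_{\le s}$ and maps $\widehat R_{\ge s+1}$ into $\widehat R_{\ge s}$. If $ws_j<w$, then $T_we_{j,s+1}\in\widehat R_{s+2}$. Hence
$$
\partial_j^+(T_w^{-1}f)=0\qquad\text{for }f\in\widehat R_{\le s}\text{ and }ws_j<w.
\tag{6.1}
$$

Two adjacent blocks form the limit of a Heisenberg double. Its commutation rule gives, for $f\in\widehat R_{\le s}$ and $g\in\widehat R_{\ge s+1}$,
$$
\{f,g\}'=\sum_j\frac{1}{2d_j}\,\partial_j^+f\;\partial_j^-g+\cdots .
\tag{6.2}
$$
In the omitted terms, the weight of the left factor changes by a non-simple root.

**Proposition 6.1.** *Let $S\subset\widehat R$ be a finite set of homogeneous elements. Suppose that $f$ and $D^sg$ log-commute for all $f,g\in S$ and all $s\ge2$. Then $T_bS\subset\widehat R_0$ for some $b\in\mathrm{Br}$.*

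*Proof.* The hypothesis is invariant under the braid group, and $T_\Delta\widehat R_s=\widehat R_{s+1}$. So assume $S\subset\widehat R_{\ge0}\cap\widehat R_{\le s}$ with $s\ge1$. It suffices to decrease $s$.

Choose $w\in W$ of maximal length such that $S'=T_w^{-1}S\subset\widehat R_{\ge0}$. We still have $S'\subset\widehat R_{\le s}$. We claim that every $\partial_j^+$ kills $S'$. For $ws_j<w$ this is (6.1).

Suppose $ws_j>w$. By maximality, $T_j^{-1}S'\not\subset\widehat R_{\ge0}$, so $\partial_j^-g\ne0$ for some $g\in S'$. Every $f\in S'$ log-commutes with $D^{s+1}g\in\widehat R_{\ge s+1}$. Separating the terms of (6.2) by the weight of the left factor gives
$$
\partial_j^+f\cdot D^{s+1}(\partial_j^-g)=0 .
$$
This proves the claim, and so $S'\subset\widehat R_{\le s-1}$. ∎

The next statement implies that the action on $\widehat R$ is faithful. We recall faithfulness being proved by Kashiwara, Kim, Oh and Park, and include a proof of the form we need.

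**Proposition 6.2.** *If $T_b\widehat R_{\le-1}=T_{b'}\widehat R_{\le-1}$, then $b=b'$.*

*Proof.* We may assume both braids are positive. By cancelling one letter at a time, it suffices to show that a positive braid $b$ can begin with the letter $i$ if and only if $e_{i,0}\in T_b\widehat R_{\le-1}$. The forward implication is clear. We prove the converse by induction on length, the case $b=1$ being trivial.

Write $b=wb_1$, where $w$ is the longest prefix of $b$ that is a reduced word. Suppose that $e_{i,0}\in T_b\widehat R_{\le-1}$ but $s_iw>w$. Then $f=T_w^{-1}e_{i,0}$ lies in $\widehat R_0\cap T_{b_1}\widehat R_{\le-1}$. This algebra is stable under all $\partial_j^-$, since $T_{b_1}\widehat R_{\le-1}$ contains the $e_{j,-1}$.

Applying suitable $\partial^-$'s to $f$ gives a nonzero multiple of some $e_{j,0}$. The two families commute, so $\partial_j^+f\ne0$. By (6.1), $ws_j>w$. By induction, $b_1$ can begin with $j$. This contradicts the choice of $w$. ∎

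## 7. Main results

**Theorem 7.1.** *Every Poisson automorphism of $\mathbb C[G^*]$ has the form $T_b\circ\mu$ with $b\in\mathrm{Br}$ and $\mu$ monomial. The braid $b$ is unique up to a power of $\Delta^2$.*

*Proof.* An automorphism $\phi$ acts on units by $K^\lambda\mapsto c(\lambda)K^{\eta\lambda}$. It permutes the points where the bracket vanishes. These are given by $I=0$ and $K_i^2=1$, so $c(\alpha_i)^2=1$. Composing with a monomial automorphism, we may take $c=1$.

Then $\phi$ fixes the identity of $G^*$. It acts on the cotangent Lie algebra $\mathfrak g$ and preserves the Cartan subalgebra spanned by the $dK^\lambda$. So $\eta\in W\rtimes\Gamma$. The braid group normalizes $\mathcal M$, and $\Gamma$ normalizes both, so we may assume that $\phi$ fixes all $K^\lambda$.

By Propositions 5.5 and 6.1, there is a braid $b$ such that all $T_b\hat x_i$ lie in $\widehat R_0$. Let $w$ be its image in $W$. All the weights $w\alpha_i$ are positive, so $w=1$ and $T_b\hat x_i\doteq e_{i,0}$. Then also $T_bD\hat x_i\doteq e_{i,1}$. Applying $\pi$ and Proposition 5.3, we see that $T_b\phi$ is monomial.

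For uniqueness, note that $T_{\Delta^2}$ is monomial. Conversely, suppose that $T_b$ is monomial. Its image in $W$ is then trivial. Lemma 5.1, with $Z'=Z_n$ and $n$ large, shows that $T_be_{i,0}$ is pointed up to a scalar. Its image under $\pi$ is a unit times $E_i$, so its highest monomial is a single $Y_v$. By (1.4), $T_be_{i,0}\doteq e_{i,2a_i}$ for some $a_i$.

Generators at adjacent vertices do not log-commute, so all $a_i$ equal one integer $a$. Hence $T_b\widehat R_{\le-1}=T_{\Delta^{2a}}\widehat R_{\le-1}$. Proposition 6.2 gives $b=\Delta^{2a}$. ∎

**Theorem 7.2.** *Let $\mathfrak g$ be simple of rank at least two, and let $q$ be transcendental over $\mathbb Q$. Every $k$-algebra automorphism of $U_q(\mathfrak g)$ has the form $T_b\circ\mu$, with $\mu$ as in (1.1). The braid $b$ is unique up to a power of $\Delta^2$. Consequently,*
$$
\operatorname{Aut}U_q(\mathfrak g)\,/\,\mathcal M\;\simeq\;\bigl(\mathrm{Br}/\langle\Delta^2\rangle\bigr)\rtimes\Gamma .
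$$

*Proof.* We use the following results of [DKP92, DP93]. Let $\varepsilon$ be a root of unity of large prime order $\ell$. The center $Z_\varepsilon$ of the De Concini–Kac specialization $U_\varepsilon$ is a Poisson algebra. Its Poisson subalgebra generated by $E_i^\ell$, $F_i^\ell$ and $K^{\ell\lambda}$ is isomorphic to $R$, compatibly with the braid action, up to rescaling the bracket and the generators. Moreover $Z_\varepsilon=R\otimes_ZZ'$, where the Harish-Chandra center $Z'$ is a Poisson central polynomial ring, finite over $Z$.

Let $\phi\in\operatorname{Aut}U$. Choose a finitely generated subring $B\subset k$, smooth over $\mathbb Q[q]$, over which $\phi^{\pm1}$ are defined. The complex points of $\operatorname{Spec}B$ at which $q$ is such an $\varepsilon$ are Zariski dense. At each of them we get an automorphism $\phi_\varepsilon$ of $U_\varepsilon$. It extends to first order in $q-\varepsilon$, so it is Poisson on $Z_\varepsilon$.

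The units of $Z'$ are scalars. By Lemma 5.1, $\phi_\varepsilon^{\pm1}$ send $E_i^\ell$ and $F_i^\ell$ to scalar multiples of theta functions in $R$. Hence $\phi_\varepsilon$ restricts to a Poisson automorphism of $R$. By Theorem 7.1, some $T_b\phi_\varepsilon$ is monomial on $R$.

We must choose $b$ independently of the point. Filter $U$ by giving $E_i,F_i$ degree one and $K^\lambda$ degree zero. If all $\phi(E_i)$ and $\phi(F_i)$ have degree at most $c$, then their $\ell$-th powers have degree at most $\ell c$. So the theta functions $\theta_u$ above have $\delta(u)$ bounded independently of $\ell$.

Up to units, there are only finitely many such theta functions. Therefore one braid $b$ and one diagram automorphism $\varsigma$ work on a Zariski dense set of points. Replace $\phi$ by $T_b\phi$.

At these points, $\phi_\varepsilon(E_i)^\ell$ is a unit times $E_{\varsigma i}^\ell$. The algebra $\operatorname{gr}U_\varepsilon$ is a domain, so $\phi_\varepsilon(E_i)$ has degree one and weight $\alpha_{\varsigma i}$. By density, $\phi(E_i)\in k[K^{\pm1}]E_{\varsigma i}$. The same reasoning applies to $F_i$ and to $\phi^{-1}$, so the coefficients are units and $\phi$ is monomial.

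Finally, if $T_b$ is monomial on $U$, then so is its semiclassical limit. Uniqueness thus follows from Theorem 7.1. ∎

**Corollary 7.3.** *The first two assertions of Theorem 7.2 also hold for the adjoint form, generated by the $E_i$, $F_i$ and $K_i^{\pm1}$, with $P$ replaced by $Q$ in (1.1).*

*Proof.* An automorphism permutes the one-dimensional modules. After a sign change, it therefore acts by $K^\lambda\mapsto K^{\eta\lambda}$. The transpose of $\eta$ permutes the characters of the simple modules of type 1. The roots are the differences of consecutive weights along the edges of weight polytopes, so $\eta$ is an automorphism of the root system. It thus preserves $P$, and the automorphism extends to $U$. Now apply Theorem 7.2. ∎

## 8. Example for $\mathfrak g=\mathfrak{sl}_3$

Here $h=3$, and each column has one vertex, so we omit the row index. We have
$$
X_p=\frac{Y_{p+1}}{Y_pY_{p+2}},\qquad \chi_p=Y_p+\frac{Y_{p+1}}{Y_{p+2}}+\frac1{Y_{p+3}} .
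$$
The weights $\beta_0,\beta_1,\beta_2$ are $\alpha_1,\ \alpha_1+\alpha_2,\ \alpha_2$. After imposing $Y_{p+6}=K^{2\beta_p}Y_p$, the generators are
$$
E_1=\chi_0,\qquad E_2=\chi_2,\qquad F_1=K_1\chi_3,\qquad F_2=K_2\chi_5,
$$
and the central monomials are
$$
t^{\omega_1}=K^{2\omega_1}Y_0Y_2Y_4,\qquad t^{\omega_2}=K^{2\omega_2}Y_1Y_3Y_5 .
$$
In the cover, $\{\chi_0,\chi_3\}'=\{\chi_{-3},\chi_0\}'=2$. These two relations fold to the two terms of $\{E_1,F_1\}=2(K_1-K_1^{-1})$.

The quotient $\mathrm{Br}/\langle\Delta^2\rangle$ is $PSL_2(\mathbb Z)$, and the diagram automorphism acts on it as conjugation by $\Delta$. Theorem 7.2 becomes
$$
\operatorname{Aut}U_q(\mathfrak{sl}_3)/\mathcal M\simeq PSL_2(\mathbb Z)\times\mathbb Z/2 .
$$
The group $\mathcal M$ has the normal subgroup $(k^\times)^2\times\operatorname{Hom}(P/2Q,k^\times)$, with quotient $\mathbb Z^3$.
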